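# Dissipative Euler flows beyond $H^{1/2}$, and exact energy flux at the exponent $5/6$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Burczak and Sattig constructed a vector field in $B^{5/6}_{2,\infty}$ with approximately constant energy flux. They offered it as evidence for the conjecture that the 3D Euler equations have dissipative solutions in $C_tH^s_x$ for every $s<5/6$. The conjecture was known for $s<1/2$. We prove it for some $s>1/2$, with a prescribed energy profile, and show that helicity need not be conserved in this class. We also construct a field in $B^{5/6}_{2,\infty}$ whose flux converges to a prescribed value for every cutoff.

## 1. Introduction

Let $\mathbb T^3=(\mathbb R/2\pi\mathbb Z)^3$. A *cutoff* is a compactly supported, Riemann integrable function $\varphi:[0,\infty)\to\mathbb R$ that equals $1$ near $0$. Put $S_\lambda=\varphi(|\nabla|/\lambda)$ and
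$$\Pi_\lambda(u)=\int_{\mathbb T^3}S_\lambda(u\otimes u):\nabla S_\lambda u\,dx .$$
If $u$ is a weak solution of the Euler equations
$$\partial_tu+\operatorname{div}(u\otimes u)+\nabla p=0,\qquad \operatorname{div}u=0,$$
then $\Pi_\lambda(u)=\frac{d}{dt}\frac12\|S_\lambda u\|_{L^2}^2$.

**Known results.** Energy is conserved in $L^3_tH^{5/6}_x$ [6]. It is conjectured that for every $s<5/6$ there are solutions in $C_tH^s_x$ with strictly decreasing energy ([1, Conjecture 1]; see also [4]).

- *Vector fields.* Examples with nonvanishing flux go back to Eyink [11]. Cheskidov and Luo [7, Lemma 6.1] treat every degree of intermittency short of the extreme one. Burczak and Sattig [1] reach the extreme space $B^{5/6}_{2,\infty}$. For a specially chosen cutoff and $\lambda=2^q$, their flux eventually stays within $\delta$ of a given value.
- *Solutions.* Buckmaster, Masmoudi, Novack and Vicol [3] obtained non-conservative solutions in $C_tH^s_x$ for all $s<1/2$; see also [13, 18]. They describe $1/2$ as a key obstruction for convex integration, and [1] suggests that it may be the threshold for flexibility. To my knowledge no exponent $s\ge1/2$ has been reached.
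- *Helicity.* The helicity $\langle u,\operatorname{curl}u\rangle$ is defined on $H^{1/2}$. Giri, Kwon and Novack [14] proved non-conservation of a generalized helicity for rougher solutions.

**Theorem 1.** *There is $s_0>1/2$ such that the following hold for the unforced Euler equations.*

*(a) For every bounded Lipschitz function $\mathcal E$ on $\mathbb R$ with $\inf\mathcal E>0$, there is a weak solution $u\in C(\mathbb R;H^{s_0}(\mathbb T^3))$ with $\|u(t)\|_{L^2}^2=\mathcal E(t)$ for all $t$.*

*(b) Every divergence-free $v\in C_c^\infty(\mathbb R\times\mathbb T^3)$ with zero spatial mean is a distributional limit of weak solutions in $C_c(\mathbb R;H^{s_0})$. On $\mathbb R^3$ there is a nonzero weak solution in $C_tH^{s_0}_x$ with compact support in space and time.*

*(c) There is a weak solution in $C_c(\mathbb R;H^{s_0}(\mathbb T^3))$ whose helicity is not constant.*

Part (a) proves the conjecture for $s\le s_0$. It realizes a prescribed flux by actual solutions, since $\int_a^b\Pi_\lambda(u)\,dt\to\frac12(\mathcal E(b)-\mathcal E(a))$. Part (b) shows that $1/2$ is not the threshold for flexibility. The exponent obtained is close to $1/2$ and is not computed. The range $s_0<s<5/6$ remains open.

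At the endpoint we strengthen the main theorem of [1] as follows.

**Theorem 2.** *For every $\Pi\in\mathbb R$ there is a divergence-free field $U$, lying in $B^{3/p-2/3}_{p,\infty}(\mathbb T^3)$ for all $1\le p\le\infty$, such that for every cutoff $\Pi_\lambda(U)\to\Pi$ as the real parameter $\lambda\to\infty$.*

**Method.** We iterate on the Euler–Reynolds system. The squared $H^{1/2}$ norm of a correction is essentially $\|\nabla R\|_{L^1}$, where $R$ is the stress. To pass $1/2$ we make this quantity decay, by alternating two steps.

1. The *sheet step* makes $\|\nabla R\|_{L^1}$ small, at a polynomial cost in all other norms. It uses the fact that the oscillating normal force of thin curved jets is a pressure gradient to leading order.
2. The *pipe step* recovers part of that cost and loses only a logarithm. Its length and time scales depend on the point, and the new length scale is essentially the distance to the new pipes.

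I borrow the Euler–Reynolds iteration [10], transport by the coarse flow [15], Mikado flows [9], concentration [5, 17], pipe dodging and iterated inversion of the divergence [3], and localization subject to conservation of angular momentum [16].

## 2. Tools

Until the limit is taken, all velocity fields are smooth and divergence-free, and all stresses are smooth and symmetric. The symbol $\nabla$ is spatial, while $\partial^\beta$ and $C^k$ refer to space-time. Write $Q_a=(-a,a)\times B_a$, $a\odot b=a\otimes b+b\otimes a$, and
$$\mathcal N_u(w)=\partial_tw+\operatorname{div}(u\odot w+w\otimes w).$$
Then $\mathcal N_u(w+w')=\mathcal N_u(w)+\mathcal N_{u+w}(w')$.

An integer $m\ge200$ is fixed in Lemma 6, and a small absolute constant $c$ in Section 3. Implicit constants may depend on $m$ and on the number of derivatives taken. They do not depend on the fields or on large parameters. Fix $\eta\in C_c^\infty(Q_{4c})$ with $\eta=1$ on $Q_{3c}$.

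**Mollification.** We mollify in space-time with a compactly supported kernel whose moments of orders $1,\dots,m-1$ vanish. At scale $1/K$ this gives
$$|\partial^\beta(g-\bar g)|\lesssim K^{|\beta|-m}\|g\|_{C^m}\quad(|\beta|\le m),\qquad |\partial^\beta\bar g|\lesssim K^{(|\beta|-m)_+}\|g\|_{C^m}.\tag{1}$$

**Directions.** Let $e$ range over the six vectors $(\mathbf e_i\pm\mathbf e_j)/\sqrt2$ with $i<j$. Every symmetric matrix can be written $S=\sum_e\Gamma_e(S)\,e\otimes e$, where $\Gamma_e$ is linear and $\Gamma_e(\mathrm{Id})=1/2$.

**Inverse divergence.** Call a compactly supported field $f$ *balanced* if $\int f\,dx=\int x\times f\,dx=0$. On a ball $B$ there is a linear operator $\mathcal R$ taking balanced $f\in C_c^\infty(B)$ to symmetric tensors in $C_c^\infty(B)$, with
$$\operatorname{div}\mathcal Rf=f,\qquad\|\mathcal Rf\|_{W^{k+1,p}}\lesssim_{k,p}\|f\|_{W^{k,p}}\quad(1<p<\infty).\tag{2}$$
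Indeed, Bogovskii's operator solves the divergence equation for scalar data of mean zero, with these support properties and bounds [12, §III.3]. Solve $\partial_jG^{ij}=f^i$. The antisymmetric part of $G$ has mean zero, so it equals $\partial_kT^{ijk}$ with $T^{ijk}=-T^{jik}$. Take
$$(\mathcal Rf)^{ij}=\tfrac12(G^{ij}+G^{ji})+\partial_k(T^{ikj}+T^{jki}).$$
By Sobolev embedding, $\mathcal R$ is also bounded on $C^k$.

Gradients of compactly supported functions and divergences of compactly supported stresses are balanced. So is $\mathcal N_u(w)$ when $w$ is balanced. Fix divergence-free $Y_k\in C_c^\infty(B_c)$ with $\int x\times Y_k=\mathbf e_k$. Any compactly supported divergence-free $w$ becomes balanced after adding the *corrector* $-\sum_kY_k\,\mathbf e_k\cdot\int x\times w$.

## 3. States and cells

Let $(u,p,R)$ be a smooth, compactly supported solution on $\mathbb R\times\mathbb T^3$ of
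$$\partial_tu+\operatorname{div}(u\otimes u)+\nabla p=\operatorname{div}R.$$
Put $D=\partial_t+u\cdot\nabla$. A *word* $Z$ of type $(j,k)$ is a composition, in any order, of $j$ spatial derivatives and $k$ copies of $D$.

**Definition.** An *$\alpha$-state* is such a triple together with locally Lipschitz functions $r,\tau:\mathbb R\times\mathbb T^3\to(0,1]$, bounded away from zero, such that with $V=r/\tau$:

- (S1) $|Zu|\le Vr^{-j}\tau^{-k}$ for $j\ge1$ and $j+k\le m+1$.
- (S2) $|ZR|\le\alpha V^2r^{-j}\tau^{-k}$ for $j+k\le m$.
- (S3) $|\nabla\log g|\le1/r$ and $|D\log g|\le1/\tau$ a.e., for $g=r$ and $g=\tau$.

Put $r_-=\inf r$, $r_+=\sup r$, and
$$J=\sup_t\int\frac{\alpha V^2}{r}\,dx,\qquad I=\sup_t\int\Big(|\nabla R|+\frac{|R|}{r}\Big)dx\lesssim J.$$

It suffices to verify (S1)–(S3) up to a constant $C\ge1$. Replacing $(r,\tau)$ by $(r/C,\tau/C^2)$ then gives an $\alpha$-state and multiplies $J$ by $C^3$.

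**Charts.** Let $X$ be the trajectory of $u$ through $P=(t_0,x_0)$, and define
$$\chi_P(t,x)=\big(t_0+\tau(P)t,\;X(t_0+\tau(P)t)+r(P)x\big).$$
*In the chart* we replace $u$ by $(u\circ\chi_P-\dot X)/V(P)$. We divide velocity perturbations by $V(P)$, and stresses and pressure perturbations by $V(P)^2$. The identity
$$\mathcal N_u(w)+\nabla q+\operatorname{div}R=\operatorname{div}R'\tag{3}$$
is invariant under this change. It says that $(u+w,p+q,R')$ again solves the Euler–Reynolds system.

By (S3), $r$ and $\tau$ stay within a factor $2$ of their values at $P$ on $\chi_P(Q_{1/10})$. In the chart $u(t,0)=0$, so $D^ku(t,0)=0$, and (S1) bounds $\nabla D^ku$ for $k\le m$. Hence all words of length at most $m$ applied to $u$ are bounded. Writing $\partial_t=D-u\cdot\nabla$, we get
$$\|u\|_{C^m(Q_{1/10})}\lesssim1,\qquad\|R\|_{C^m(Q_{1/10})}\lesssim\alpha.$$

For $a$ below an absolute constant,
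$$\chi_P(Q_a)\cap\chi_{P'}(Q_a)\ne\emptyset\quad\Longrightarrow\quad\chi_{P'}(Q_a)\subset\chi_P(Q_{20a}).\tag{4}$$
To see this, note that the scales at $P$ and $P'$ agree within a factor $4$. In the chart of $P$ we have $|u|\le C|x|$. The trajectory of $P'$ passes within $5a$ of the origin, so it stays within $10a$ for $|t|\le9a$. This gives (4). Since the trajectory solves an ODE with $C^m$ right side, the transition maps are bounded in $C^{m+1}$.

Fix $c$ so small that (4) holds for $a\le20c$, and that flows obeying the spatial Lipschitz bound of a chart have gradient close to $\mathrm{Id}$ on $Q_{400c}$.

**Cells.** Choose a maximal family of points $P_i\in\operatorname{supp}R$ for which the sets $\chi_i(Q_{c/20})$ are disjoint. It is finite. By (4), the sets $\chi_i(Q_c)$ cover $\operatorname{supp}R$.

Call $\Omega_i=\chi_i(Q_{6c})$ a *cell*. By (4) and comparison of volumes, each cell meets boundedly many others. Hence, summing over the cells present at a given time,
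$$\sum V(P_i)^2r(P_i)^2\lesssim J/\alpha,\qquad\sum r(P_i)^3\lesssim1.\tag{5}$$
Let $\eta_i$ be a fixed bump in chart $i$, equal to $1$ on $Q_c$ and supported in $Q_{2c}$. Put $R_i=R\,\eta_i\prod_{j<i}(1-\eta_j)$. Then $R=\sum R_i$, and $\|R_i\|_{C^m}\lesssim\alpha$ in chart $i$.

A *step* is a solution of (3) with $w=\sum w_i$, where $w_i$ is divergence-free and supported in $\Omega_i$, and $q,R'$ are supported in $\bigcup\Omega_i$. Suppose that $\frac12\le s\le\frac34$ and that $\|w_i(t)\|_{H^s}^2\le\alpha Y$ in the charts. Then
$$\|w(t)\|_{H^s}^2\lesssim YJr_-^{1-2s},\qquad\Big|\int w(t)\cdot\phi\,dx\Big|\lesssim(YJ)^{1/2}r_+^{3/2}\|\nabla\phi\|_{L^\infty}.\tag{6}$$
For the first bound, bounded overlap in the Gagliardo seminorm gives $\|w\|_{H^s}^2\lesssim\sum\|w_i\|_{H^s}^2$; now rescale and use (5). For the second, use $\int w_i\,dx=0$, Cauchy–Schwarz and (5).

## 4. The pipe step

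**Proposition 3.** *If $\alpha$ is small enough, one step turns any $\alpha$-state into an $\alpha^{0.99}$-state with*
$$J'\lesssim\log(1/\alpha)\,\big(I+\alpha^{0.01}J\big),\qquad\alpha r\le r'\le r/2,\qquad\tau'\le\tau/2.$$
*In (6) one can take $Y\lesssim\alpha^{-1.4s}$.*

**Proof.** Put
$$K=\alpha^{-1/100},\qquad\ell=K^{-10},\qquad\epsilon=K^{-60},\qquad h=\ell\epsilon,$$
$$F=|\nabla R|+\frac{|R|}{r}+\frac{\alpha V^2}{Kr}.$$
In any chart,
$$\alpha/K\lesssim F\lesssim\alpha,\qquad|\partial\log F|\lesssim K.\tag{7}$$

Until the end of part 3 we work in the chart of cell $i$. Write $b\in\mathcal S(M)$ if $|\partial^\beta b|\lesssim MK^{|\beta|}$ for all $\beta$. Write $b\in\mathcal F$ if $b$ is supported in $\operatorname{supp}\eta$ and $|\partial^\beta b|\lesssim FK^{3|\beta|}$ pointwise for all $\beta$.

By (7), a function $b\in\mathcal S(K\alpha)$ with that support and with $|b|\lesssim F$ lies in $\mathcal F$. The class $\mathcal F$ is stable under $K^{-3}\partial$ and under multiplication by $\mathcal S(1)$.

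**1. Amplitudes.** Mollify $u$ and $R_i$ at scale $1/K$, obtaining $\bar u$ and $\bar R$. Let $\bar D=\partial_t+\bar u\cdot\nabla$, and solve $\bar D\Phi=0$, $\Phi(0,x)=x$ on $Q_{400c}$. By (1) and differentiation of the flow equation, $\bar u$, $\nabla\Phi$, $(\nabla\Phi)^{-1}$ and their first derivatives lie in $\mathcal S(1)$.

With $C_1$ a large constant, set
$$\rho=C_1\big(|\bar R|^2+\alpha^2K^{-2}\big)^{1/2},\qquad a_e=\eta\,\rho^{1/2}\,\Gamma_e\big(\nabla\Phi\,(\mathrm{Id}-\bar R/\rho)\,\nabla\Phi^T\big)^{1/2}.$$
The argument of $\Gamma_e$ is close to $\mathrm{Id}$. Since $|\partial^\beta\bar R|\lesssim\rho K^{|\beta|}$, the chain rule gives $a_e\in\mathcal S(\alpha^{1/2})$. Also $a_e^2$ is linear in $\eta^2\rho\,\mathrm{Id}-\bar R$, and $|\nabla\rho|\lesssim|\nabla\bar R|$. With $E=(\nabla\Phi)^{-1}e$ we therefore have
$$\sum_ea_e^2\,E\otimes E=\eta^2\rho\,\mathrm{Id}-\bar R,\qquad a_e^2+|\nabla a_e^2|\lesssim F.\tag{8}$$

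**2. Disjoint pipes.** Complete $e$ to an orthonormal basis $(e_1,e_2,e)$. Put $\xi_k=\Phi\cdot e_k$ and $E_k=(\nabla\Phi)^{-1}e_k$. The fields $E_1,E_2,E$ commute and are divergence-free. For a shift $\zeta_0$ to be chosen, let
$$\zeta=(\xi_1,\xi_2)/\ell-\zeta_0\in\mathbb R^2/\mathbb Z^2,\qquad\varrho=\epsilon+\operatorname{dist}(\zeta,\mathbb Z^2).$$
Note that $\bar D\zeta=0$ and $E\cdot\nabla\zeta=0$.

Fix a smooth $\Psi_0$ supported in the unit disc, with $\int\Psi_0=0$ and $\int(\partial_1\Psi_0)^2=1$. Let $\Psi$ be the periodization of $\Psi_0(\cdot/\epsilon)$, and let $\Psi_1=\partial_1\Psi$. Then $\Psi_1^2$ has mean $1$. With $\psi=\ell a_e\Psi(\zeta)$, define the divergence-free field
$$w_e=(E_1\cdot\nabla\psi)E-(E\cdot\nabla\psi)E_1=a_e\Psi_1(\zeta)E+\ell\,\Psi(\zeta)\,b_e,$$
where $b_e=(E_1\cdot\nabla a_e)E-(E\cdot\nabla a_e)E_1$. Here $b_e\in\mathcal S(K\alpha^{1/2})$, and $|a_eb_e|\lesssim F$ by (8).

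We have $|w_e|+h|\nabla w_e|\lesssim K^{10}$, and $w_e(t)$ is supported on a set of measure $O(\epsilon^2)$. Thus $\|w_e\|_{H^s}^2\lesssim\alpha h^{-2s}$, which gives the bound on $Y$.

Choose the shifts one family at a time, so that all the $w_e$, from all cells, have disjoint supports. To see that this is possible, consider a family already placed in a cell $j$ that meets cell $i$, where $j=i$ is allowed.

Follow a point of its support along the mollified flow of chart $j$ to time $0$ of that chart. The path stays in the domain of $\Phi$, by (4), and ends within $h$ of one of $O(\ell^{-2})$ line segments. Both mollified velocities are $O(K^{-m})$-close to $u$, so $\Phi$ changes by at most $h$ along the path.

The image of that support under $(\xi_1,\xi_2)$ is therefore covered by $O(\ell^{-2}h^{-1})$ discs of radius $O(h)$. This forbids a set of shifts of measure $O(\ell^{-2}h^{-1}\epsilon^2)=O(K^{-30})$. Only boundedly many families matter, so an allowed shift exists.

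Let $w_i$ be $\sum_ew_e$ plus its corrector. To estimate the corrector, write $\int x\times w_e$ in the coordinates $\Phi$. The profiles $\Psi,\Psi_1$ have mean zero, and each integration by parts gains a factor $\ell K$. So every derivative of the corrector is $O(K^{-n})$ for every $n$.

**3. The new stress.** We use three terms.

- A *spike* is the periodization of $\epsilon^{-2}\vartheta_0(\cdot/\epsilon)$ minus its mean, for a fixed $\vartheta_0\in C_c^\infty(\mathbb R^2)$.
- A *tail* is a periodic function with $|\nabla^j\vartheta|\lesssim\varrho^{-1-j}$ for all $j$.
- A *good stress* is a sum of boundedly many terms $\ell\,b\,\vartheta(\zeta)$, with $b\in\mathcal F$ and $\vartheta$ a tail.

The functions $\Psi\Psi_1$ and $\Psi^2$ are tails. Hence $w_e\otimes w_e-a_e^2\Psi_1^2E\otimes E$ is a good stress. Moreover,
$$\operatorname{div}(a_e^2\Psi_1^2E\otimes E)=\Psi_1^2\operatorname{div}(a_e^2E\otimes E),\qquad\operatorname{div}(a_e^2E\otimes E)\in\mathcal F.$$
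The linear term has the form
$$\bar Dw_e+w_e\cdot\nabla\bar u=b'\,\epsilon^{-1}\Psi_1+b''\,\epsilon^{-2}\Psi,\qquad b',b''\in\mathcal S(K^{-9}\alpha).$$
The functions $\Psi_1^2-1$, $\epsilon^{-1}\Psi_1$ and $\epsilon^{-2}\Psi$ are spikes. By (8) and disjointness,
$$\mathcal N_{\bar u}\Big(\sum_e w_e\Big)-\nabla(\eta^2\rho)+\operatorname{div}\bar R=\operatorname{div}(\text{good stress})+\sum b\,\vartheta(\zeta),\tag{9}$$
where each $b\in\mathcal F$ and each $\vartheta$ is a spike.

Any nonempty product of the operators $\Delta^{-1}$ and $\partial_k\Delta^{-1}$ on $\mathbb R^2/\mathbb Z^2$ maps spikes to tails. Indeed, the $j$-th derivatives of its kernel are $O(\operatorname{dist}(\cdot,\mathbb Z^2)^{-1-j})$. Differentiate the spike where $\varrho\lesssim\epsilon$, and the kernel elsewhere.

Given a term $b\,\vartheta(\zeta)$ with $\vartheta$ of mean zero, put
$$T^{ijk}=\ell^2b^i\,(E_1^jE_1^k+E_2^jE_2^k)\,(\Delta^{-1}\vartheta)(\zeta),\qquad S^{ij}=\partial_k(T^{ijk}+T^{jik}-T^{kij}).$$
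Then $S$ is symmetric and $\partial_jS^{ij}=\partial_j\partial_kT^{ijk}$. Expanding the derivatives gives
$$b\,\vartheta(\zeta)=\operatorname{div}S+\ell K^3\sum b'\,\vartheta'(\zeta),\qquad b'\in\mathcal F,\quad\vartheta'\in\{\Delta^{-1}\vartheta,\ \partial_k\Delta^{-1}\vartheta\}.$$

Iterate this $N$ times, starting from (9). All the stresses produced are good, and the remainder has $C^m$ norm $O(K^{-7N}h^{-m-1})$. Take $N=N(m)$ large and include the corrector. We obtain
$$\mathcal N_{\bar u}(w_i)-\nabla(\eta^2\rho)+\operatorname{div}\bar R=\operatorname{div}S_i+f_i,$$
with $S_i$ good and $\|f_i\|_{C^m}\lesssim K^{-200}$. The field $f_i$ is balanced because all the other terms are. Thus (3) holds with
$$R'=\sum_i\Big[S_i+\mathcal Rf_i+(R_i-\bar R_i)+(u-\bar u_i)\odot w_i\Big]+\sum_{i<j}w_i\odot w_j.\tag{10}$$
Here $\mathcal R$ acts on $B_{4c}$, and each bracket is transferred back from its chart. In the last sum only terms containing a corrector survive.

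**4. The new scales.** Fix a smooth $\omega\ge0$ that vanishes on $Q_{4c}$ and equals $1$ outside $Q_{5c}$. To each family of pipes associate the function $\ell\min(1,\varrho+\omega)$, extended by $\ell$ outside its cell. Let $d$ be the minimum of $\ell$ and all these functions, so that $h\le d\le\ell$. Define
$$\alpha'=K\alpha=\alpha^{0.99},\qquad r'=rd,\qquad\alpha'V'^2=F\ell^2r/d,\qquad\tau'=r'/V'.$$

At a given point, use units in which $r=\tau=1$. These are comparable to the units of every cell containing the point. By (7), $V'^2\gtrsim K^{-2}\ell^2/d$. Hence
$$V'\gtrsim K^{-6},\qquad\tau'\lesssim K^{-4},\qquad\alpha'V'^2\gtrsim K^{-111}.\tag{11}$$
On the pipes, $d\le2h$ and $V'\gtrsim K^{24}$.

Write $g\in\mathcal W_n(M)$ if $|Zg|\lesssim Md^{-j}\tau'^{-k}$ for all words of length at most $n$. If $D$ is replaced by $D+v\cdot\nabla$, a word of type $(j,k)$ applied to $g$ becomes a sum of products
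$$(Z_1v)\cdots(Z_lv)\,(Z_0g).\tag{12}$$
These contain $j+l$ spatial letters and $k-l$ letters $D$ in total, and $Z_1,\dots,Z_l$ are shorter than the original word. So if $v\in\mathcal W_m(V')$, the replacement does not change the classes $\mathcal W_n$ for $n\le m+1$.

By (1), $u-\bar u_i$ and $R_i-\bar R_i$ lie in $\mathcal W_m(K^{-m})$. We may therefore compute with $\bar D$. It annihilates functions of $\zeta$, and it costs at most $K^3\lesssim1/\tau'$ on the coefficients. A spatial derivative of a profile costs $(\ell\varrho)^{-1}\le1/d$. It follows that
$$S_i\in\mathcal W_m(F\ell^2/d),\qquad w_i\in\mathcal W_{m+1}\big(\min(K^{10},V')\big).$$
The other terms of (10) lie in $\mathcal W_m(K^{-190})$.

Since $w\in\mathcal W_{m+1}(V')$, we may now pass to $D'=D+w\cdot\nabla$. With (11), this proves (S2) up to a constant. It also proves (S1) for the summand $w$ of $u+w$. For the summand $u$, the word $Z_0$ in (12) always contains a spatial letter. So $|Z_0u|\lesssim1$ by the old (S1), which suffices because $V'/d=1/\tau'\ge1$.

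For (S3), note that $|\nabla d|\lesssim1$ and $|Dd|\lesssim\ell+K^{-m}$. By (7) and (11), for $g=r'$ and $g=\tau'$,
$$|\nabla\log g|\lesssim1/d,\qquad|D'\log g|\lesssim K+(\ell+|w|)/d\lesssim1/\tau'.$$

Finally, $\alpha'V'^2/r'=F\ell^2/d^2$. We have $\ell^2/d^2\le1+\sum\varrho^{-2}$, where the sum runs over the families whose cells contain the point. On a ball of radius $\ell$ in a chart, $F$ varies by a bounded factor, by (7), and $\varrho^{-2}$ has average $O(\log K)$. By bounded overlap,
$$J'\lesssim\log K\,\sup_t\int F\,dx\le\log K\,(I+J/K).$$
Normalize the constants as in Section 3. The bounds on $r'$ and $\tau'$ follow from $h\le d\le\ell$ and (11). ∎

## 5. The sheet step

Call $g$ *$M$-tame* if $|\partial^\beta g|\lesssim_\beta M^{1+|\beta|}$ for all $\beta$, where $M$ is a large parameter. Let $\|f\|_*=\sup_t\|f(t)\|_{L^1}$, and write $O_*(\delta)$ for a term with $\|\cdot\|_*\lesssim\delta$. In Lemmas 4 and 5 all exponents $C$ are absolute. In particular they do not depend on $m$.

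We use the following inequality. Let $\vartheta$ be $1$-periodic with $\|\vartheta\|_{L^1}\lesssim1$. Suppose $|\nabla\phi|\ge1/4$ and $|\nabla\phi|+|\nabla^2\phi|\le M^C$. Then for $b$ supported in $B_{4c}$,
$$\int|b|\,|\vartheta(\lambda\phi)|\,dx\lesssim\|b\|_{L^1}+M^C\lambda^{-1}\|b\|_{W^{1,\infty}}.\tag{13}$$
To prove it, write $|\vartheta|$ as its mean plus the derivative of a bounded function, and integrate by parts.

**Lemma 4.** *Let $u,\phi,A$ be $M$-tame on $Q_{5c}$, with $|\nabla\phi|\ge1/2$ and $\operatorname{supp}A\subset\operatorname{supp}\eta$. For a unit vector $e'$ put*
$$T=\nabla\phi\times e',\qquad b_1=A(T\cdot\nabla A)T,\qquad b_2=A^2\,T\cdot\nabla T.$$
*If $\lambda$ is a sufficiently large power of $M$, there is a balanced, $\lambda^C$-tame field $w$ supported in $Q_{4c}$ with*
$$\mathcal N_u(w)=(2+g_1)b_1+(1+g_2)b_2+O_*(M^C/\lambda),\qquad g_i=\sum_k\gamma_k(t)^2\,\vartheta_i(\theta_k).$$
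*Here $\sum\gamma_k^2=1$, and each $\vartheta_i$ is $1$-periodic with mean zero and $\|\vartheta_i\|_{L^1}\lesssim1$. The phases are $\theta_k=\lambda\phi_k+k/2$, where $\|\phi_k-\phi\|_{C^2_x(B_{4c})}\le\lambda^{-2}$ on $\operatorname{supp}\gamma_k$. The functions $\gamma_k,\vartheta_i,\phi_k$ are $\lambda^C$-tame.*

**Proof.** Put $\sigma=\lambda^{-3}$ and $\epsilon=\lambda^{-8}$. Let $\gamma_k(t)=\gamma(t/\sigma-k)$, where $\gamma\in C_c^\infty(-1,1)$ is chosen so that $\sum\gamma_k^2=1$.

Fix $\Psi_0\in C_c^\infty(-1,1)$ with $\int\Psi_0=0$ and $\int\Psi_0'^2=1$. Let $\Psi$ be the $1$-periodization of $\epsilon^{1/2}\Psi_0(\cdot/\epsilon)$. Then $\Psi'^2$ has mean $1$, and $\Psi\Psi''$, $\Psi\Psi'$, $\Psi^2$ are bounded in $L^1$. Also $\|\Psi\|_{L^1}+\|\Psi'\|_{L^1}\lesssim\lambda^{-4}$.

Freeze $A$ and $\phi$ at time $k\sigma$, and define
$$W_k=\lambda^{-1}\nabla\big[A\,\Psi(\lambda\phi+k/2)\big]\times e'=A\Psi'\,T+\lambda^{-1}\Psi\,\nabla A\times e'.$$
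Since $\lambda W_k\cdot\nabla\phi=-\Psi\,T\cdot\nabla A$, the product rule and (13) give
$$W_k\cdot\nabla W_k=(\Psi'^2-\Psi\Psi'')\,b_1+\Psi'^2\,b_2+O_*(M^C/\lambda).\tag{14}$$
Set $\vartheta_1=\Psi'^2-\Psi\Psi''-2$ and $\vartheta_2=\Psi'^2-1$.

Let $X_k$ be the flow of $u$ starting at time $k\sigma$. On $\operatorname{supp}\gamma_k$ it is $M^C$-tame and $M^C\sigma$-close to the identity in $C^3_x$. Put
$$\phi_k=\phi(k\sigma)\circ X_k^{-1},\qquad w_k=(\nabla X_k\,W_k)\circ X_k^{-1},\qquad w=\sum_k\gamma_kw_k.$$
The summands are divergence-free. They have disjoint supports, because $w_k$ lives where $\operatorname{dist}(\theta_k,\mathbb Z)\le\epsilon$, while $|\theta_{k+1}-\theta_k-\frac12|\le2/\lambda$.

We have $(\partial_t+u\cdot\nabla)w_k=w_k\cdot\nabla u$. So the linear part of $\mathcal N_u(w)$ is
$$\sum_k\big(\gamma_k'w_k+2\gamma_kw_k\cdot\nabla u\big)=O_*(M^C\sigma^{-1}\lambda^{-4})=O_*(M^C/\lambda).$$
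The quadratic part is
$$\sum_k\gamma_k^2\,\big[\nabla X_k\,(W_k\cdot\nabla W_k)+\nabla^2X_k(W_k,W_k)\big]\circ X_k^{-1}.$$
Insert (14), replace $\nabla X_k$ by $\mathrm{Id}$, drop $\nabla^2X_k$, and replace $b_i(k\sigma)\circ X_k^{-1}$ by $b_i(t)$. By (13), these replacements cost $O_*(M^C\sigma)$.

Finally, add the corrector. We have $\int x\times w_k=\int X_k\times(\nabla X_k\,W_k)$, and $\Psi,\Psi'$ have mean zero. Repeated integration by parts shows that every derivative of the corrector is $O(\lambda^{-n})$ for every $n$. ∎

The next lemma realizes a smooth force in the strong $L^1$ norm.

**Lemma 5.** *Let $u$ and $a$ be $M$-tame on $Q_{5c}$, with $\operatorname{supp}a\subset Q_{3c}$, and let $|e|=1$. There are $M^C$-tame $w,q$ supported in $Q_{4c}$, with $w$ balanced, such that*
$$\mathcal N_u(w)+\nabla q=\operatorname{div}(a^2e\otimes e)+O_*(1/M).$$

**Proof.** Choose an orthonormal basis with $n\times e'=e$. Apply Lemma 4 with $\phi=n\cdot x$ and $A=a$. Then $T=e$ and $b_2=0$, so
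$$\mathcal N_u(w_1)=\operatorname{div}(a^2e\otimes e)+fe+O_*(M^C/\lambda).$$
Here $f=g_1b$ with $b=a\,e\cdot\nabla a$, and $\|f\|_*\le M^C$.

We cancel $fe$ with slightly bent sheets normal to $e$. Let $\Theta$ be periodic with $\Theta''=\vartheta_1$ and $|\Theta|+|\Theta'|\lesssim1$. Put $G=\lambda^{-2}b\sum\gamma_k^2\,\Theta(\theta_k)$. Then
$$|\nabla G|\le M^C/\lambda,\qquad\nabla^2G=f\,n\otimes n+O_*(M^C/\lambda).$$

Apply Lemma 4 again, with the same $e'$, the background $u+w_1$, and
$$\tilde\phi=e\cdot x+\lambda^{1/2}G,\qquad\tilde A=\lambda^{-1/4}\eta.$$
These data are $\lambda^C$-tame. Take the new frequency $\tilde\lambda$ to be a sufficiently large power of $\lambda$, and call the resulting field $w_2$.

Write $\delta=M^C\lambda^{-1/2}$. Uniformly, $\nabla\tilde\phi=e+O(\delta)$, $\tilde T=-n+O(\delta)$ and $\tilde b_1=O(\delta)$. Since $\eta=1$ on $\operatorname{supp}G$,
$$\tilde b_2=(\nabla^2G\,\tilde T)\times e'=-fe+O_*(\delta)=-f\,\nabla\tilde\phi+O_*(\delta).$$
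These remainders are $\lambda^C$-tame. By (13) they remain $O_*(\delta)$ after multiplication by $\tilde g_i$. Therefore
$$\mathcal N_u(w_1+w_2)=\operatorname{div}(a^2e\otimes e)-\tilde g_2\,f\,\nabla\tilde\phi+O_*(\delta).$$

The middle term is almost a gradient. Let $\tilde\Theta$ be a bounded periodic primitive of $\tilde\vartheta_2$, and put
$$q=\tilde\lambda^{-1}f\sum_k\tilde\gamma_k^2\,\tilde\Theta(\tilde\theta_k).$$
Then $\nabla q=\tilde g_2\,f\,\nabla\tilde\phi+O_*(\delta)$. Choose $\lambda$ so that $\delta\le1/M$. ∎

**Lemma 6.** *One can fix $m\ge200$ so that the following holds for large $L$. Suppose $\|u\|_{C^m(Q_{6c})}+\|R\|_{C^m}\le L$ and $\operatorname{supp}R\subset Q_{2c}$. Then (3) has a solution $w,q,R'$ supported in $Q_{4c}$ with*
$$\|w\|_{C^{m+1}}+\|R'\|_{C^m}\le L^{C(m)},\qquad\|R'\|_*+\|\nabla R'\|_*\le L^{-2}.$$

**Proof.** Mollify at scale $1/L$, so that $\bar u$ and $\bar R$ are $L$-tame. Fix $\eta_0\in C_c^\infty(Q_{3c})$ equal to $1$ on $Q_{5c/2}$. With $C_1$ a large constant, put $a_e=\eta_0\,\Gamma_e(C_1L\,\mathrm{Id}-\bar R)^{1/2}$. Then
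$$\sum_ea_e^2\,e\otimes e=C_1L\eta_0^2\,\mathrm{Id}-\bar R.$$

Apply Lemma 5 six times. Each time take $M\ge L^4$ to be a suitable power of $L$, and add the earlier perturbations to the background $\bar u$. Absorb $C_1L\eta_0^2$ into the pressure. This gives $L^{C_2}$-tame $w,q$, with $C_2$ absolute, such that
$$f=\mathcal N_{\bar u}(w)+\nabla q+\operatorname{div}\bar R$$
is balanced and $\|f\|_*\lesssim L^{-4}$.

Since $|f|\le L^C$, interpolation gives $\sup_t\|f\|_{L^p}\lesssim L^{-3}$ for some absolute $p>1$. Put
$$R'=\mathcal Rf+(R-\bar R)+(u-\bar u)\odot w.$$
By (2), the first term is $O(L^{-3})$ in $W^{1,1}$. By (1), the others are $O(L^{2-m+2C_2})$ in $C^1$. Fix $m\ge\max(200,\,2C_2+5)$. The polynomial bounds follow from tameness. ∎

**Proposition 7.** *There is an integer $n\ge1$ such that, for all large $L$, one step turns any $L^{-1}$-state into an $\alpha_1$-state with*
$$\alpha_1=L^{-\kappa},\qquad\kappa=0.99^{-n},\qquad I_1+\alpha_1^{0.01}J_1\lesssim J/L.$$
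*The function $r$ is unchanged and $\tau$ decreases. The constant $Y$ in (6) is at most a fixed power of $L$.*

**Proof.** Colour the cells with boundedly many colours, so that cells of one colour are disjoint. Treat the colours in turn. In cell $i$ apply Lemma 6 to $R_i$, including the earlier perturbations in the background and replacing $L$ by a suitable fixed power of $L$. By (5), $I_1\lesssim L^{-2}\cdot LJ$.

By these bounds and (12), there is a fixed $C_3$ with the following property. In units where $r=\tau=1$, the left sides of (S1) and (S2) for the new triple are at most $L^{C_3}$. So are $|D'\log r|$ and $|D'\log\tau|$.

Choose $n$ with $\kappa\ge100(C_3+2)$, and put $\tau_1=L^{-(C_3+\kappa)/2}\tau$. Then $V_1\ge L^{C_3}V$ and $\alpha_1V_1^2=L^{C_3}V^2$, so (S1)–(S3) hold. Finally $J_1=L^{C_3+1}J$, which gives $\alpha_1^{0.01}J_1\le J/L$. ∎

## 6. The iteration, and Theorem 1(b), (c)

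A *cycle* consists of Proposition 7 followed by $n$ applications of Proposition 3. It takes an $L^{-1}$-state to an $L^{-1}$-state. Using $I\lesssim J$ in all pipe steps but the first, we get
$$J_{\rm new}\le(C\log L)^n\,L^{-1}J.$$
Since $C$ and $n$ do not depend on $L$, we can **fix $L$ so large that $J_{\rm new}\le J/2$**. From now on constants may depend on $L$.

A cycle at least halves $r$ and $\tau$. It reduces $r$ by at most the factor $\Lambda=L^{n\kappa}$. Fix $s_1$ with
$$0<2s_1-1\le10^{-3},\qquad\Lambda^{2s_1-1}<2.$$

Iterate the cycle from any $L^{-1}$-state. By (6), the increments in cycle $k$ have squared $C_tH^{s_1}_x$ norm
$$\lesssim\big(\Lambda^{2s_1-1}/2\big)^k\,J\,r_-^{1-2s_1}.$$
Also $\sup_t\|R_k\|_{L^1}\le J_k\to0$. So the velocities converge in $C_tH^{s_1}_x$ to a weak Euler solution $u_\infty$, and for all $t$,
$$\|u_\infty-u\|_{H^{s_1}}^2\lesssim Jr_-^{1-2s_1},\qquad\Big|\int(u_\infty-u)\cdot\phi\,dx\Big|\lesssim J^{1/2}r_+^{3/2}\|\nabla\phi\|_{L^\infty}.\tag{15}$$

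The time support grows in total by $O(\sup\tau)$. If a triple is supported in a spatial ball, trajectories starting in that ball stay there. Hence the radius of the ball grows in total by $O(r_+)$.

We prove (b) and (c) with exponent $s_1$. Any $s_0\in(1/2,s_1)$ will then serve for all three parts.

**Proof of (b).** Write $v=\Delta z$ with $z$ divergence-free. Take $p=0$ and
$$R=(\nabla+\nabla^T)\partial_tz+v\otimes v.$$
For a large constant $V_0$ depending on $v$, the constant scales $r=r_0$ and $\tau=r_0/V_0$ define an $L^{-1}$-state for every $r_0\le1$. It has $J\lesssim_v1/r_0$. By (15), $u_\infty\to v$ in distributions as $r_0\to0$.

If $z\ne0$ is supported in a small ball, this gives a nonzero solution $U$ supported in a slightly larger ball. All the approximating pressures are supported there too. So $U$ satisfies the weak formulation against every test field that is divergence-free on that ball, and it is also a solution on $\mathbb R^3$. ∎

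**Proof of (c).** The field $G=(\sin x_3,\cos x_3,0)$ satisfies $\operatorname{curl}G=G$ and $G\cdot\nabla G=0$. Take $\gamma\in C_c^\infty(\mathbb R)$ with $\gamma(0)=1$, and put
$$u=\gamma(\alpha t)\,G,\qquad p=0,\qquad R=-\alpha\gamma'(\alpha t)\,(\nabla G+\nabla G^T).$$
With $r=1$ and a small constant $\tau$ independent of $\alpha$, this is an $\alpha$-state with $J\lesssim\alpha$.

Let $\alpha=L^{-0.99^{-N}}$ with $N$ large, so that $N=O(\log\log(1/\alpha))$. After $N$ pipe steps we reach an $L^{-1}$-state. Throughout these steps,
$$J\lesssim\alpha\,(C\log(1/\alpha))^N=\alpha^{1-o(1)},\qquad r_-\ge\alpha^{100},\qquad Y\lesssim\alpha^{-0.71}.$$
By (6), each increment has squared $H^{s_1}$ norm at most $\alpha^{0.19-o(1)}$.

Now run the cycles. By (15), $\|u_\infty(0)-G\|_{H^{s_1}}\to0$ as $N\to\infty$. Helicity is continuous on $H^{1/2}$, so for large $N$ it is nonzero at $t=0$. It vanishes for large $|t|$. ∎

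## 7. Prescribing the energy: Theorem 1(a)

We superpose disjointly supported copies of $U$. Rescale $U$ so that it is supported in $(0,1)\times B_1$. Let $g$ be the multiple of $\|U(t)\|_{L^2}^2$ with $\int g=1$.

**Regularity of $g$.** Put $\beta(s)=4s/(5-2s)$. Let $U_\epsilon$ be a spatial mollification of $U$ with an even kernel. The commutator estimate of [8] and Bernstein's inequality give
$$\big|\|U\|_{L^2}^2-\|U_\epsilon\|_{L^2}^2\big|\lesssim\epsilon^{2s_1},$$
$$\Big|\frac d{dt}\|U_\epsilon\|_{L^2}^2\Big|\lesssim\|(U\otimes U)_\epsilon-U_\epsilon\otimes U_\epsilon\|_{L^1}\|\nabla U_\epsilon\|_{L^\infty}\lesssim\epsilon^{3s_1-5/2}.$$
Optimizing in $\epsilon$ shows that $g\in C^{\beta(s_1)}$. Fix $\beta$ with $\beta(s_0)<\beta<\beta(s_1)$.

**Copies.** The field $(r/\tau)\,U\big((t-t_0)/\tau,(x-x_0)/r\big)$ is a solution. Its energy is $\mu\,g((t-t_0)/\tau)$, where $\mu$ is a fixed multiple of $r^5\tau^{-2}$. For $r\le1$ its squared $H^{s_0}$ norm is
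$$\lesssim\mu r^{-2s_0}\approx\mu^{1-2s_0/5}\tau^{-4s_0/5}.\tag{16}$$

**Decomposing $\mathcal E$.** Define
$$\mathcal A_\tau f(t)=\frac1N\sum_{k\in\mathbb Z}f(k\tau/N)\,g(t/\tau-k/N).$$
With $[\cdot]_\beta$ the Hölder seminorm, we have
$$\tau^{-\beta}\|f-\mathcal A_\tau f\|_\infty+[f-\mathcal A_\tau f]_\beta\le C_*[f]_\beta+o_N(1)\,\tau^{-\beta}\|f\|_\infty,\tag{17}$$
where $C_*\ge1$ does not depend on $N$. To check this, scale to $\tau=1$, and near a point $t_0$ split $f=f(t_0)+(f-f(t_0))$. The second part contributes $O([f]_\beta)$. For the first part, $\mathcal A_11$ tends to $1$ uniformly and is bounded in $C^{\beta(s_1)}$, so it tends to $1$ in $C^\beta$.

Choose $\theta\in(0,1)$ so small that
$$\varkappa:=2C_*\theta^\beta\le\tfrac12,\qquad\varkappa^{1-2s_0/5}\,\theta^{-4s_0/5}<1.$$
This is possible because $\beta>\beta(s_0)$. Put
$$\tau_j=\tau_0\theta^j,\qquad H_j=\frac{\inf\mathcal E}{4C_*}(2C_*)^j\tau_0^{-\beta},\qquad\delta_{j+1}=H_{j+1}\tau_j^\beta,$$
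$$f_0=\mathcal E,\qquad f_{j+1}=f_j-\mathcal A_{\tau_j}(f_j-2\delta_{j+1}).$$

Take $\tau_0$ small enough that $[\mathcal E]_\beta\le H_0$. We claim that $[f_j]_\beta\le H_j$, and that $\delta_j\le f_j\le3\delta_j$ for $j\ge1$. Under these hypotheses $\tau_j^{-\beta}\|f_j\|_\infty/H_j$ is bounded independently of $j$ and $\tau_0$. So for one large $N$, the right side of (17) for $f_j-2\delta_{j+1}$ is at most $2C_*H_j=H_{j+1}$. This closes the induction.

We also have $f_j\ge2\delta_{j+1}$ for all $j$, and $f_j\to0$ uniformly. Consequently
$$\mathcal E(t)=\sum_{j\ge0}\sum_{k\in\mathbb Z}\mu_{j,k}\,g(t/\tau_j-k/N),\qquad0\le\mu_{j,k}\lesssim\varkappa^j,$$
with constants independent of $\tau_0$.

Realize each nonzero term by a copy of $U$. Its radius is $O(\tau_j^{2/5})$. Copies with the same $j$ and the same $k\bmod N$ have disjoint time supports, so they can share one ball. For small $\tau_0$, all these balls, $N$ for each $j$, fit disjointly in $\mathbb T^3$.

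By (16) and the choice of $\theta$, the sum of the copies converges in $H^{s_0}$, uniformly in time. It is a weak solution with energy $\mathcal E$. ∎

## 8. Proof of Theorem 2

Let $H:\mathbb R^3\setminus\{0\}\to\mathbb C^3$ be smooth and homogeneous of degree $-7/3$, with $\xi\cdot H(\xi)=0$ and $H(-\xi)=\overline{H(\xi)}$. Put
$$U=\sum_{k\ne0}H(k)e^{ik\cdot x}.$$
The dyadic block of $U$ at frequency $\lambda$ is the periodization of $\lambda^{2/3}\Xi(\lambda x)$, for a fixed Schwartz function $\Xi$. Its $L^p$ norm is $O(\lambda^{2/3-3/p})$, which gives the stated regularity.

**The limit exists.** On $\{\xi_1+\xi_2+\xi_3=0\}$ define
$$\mathcal T=i\,\big(H(\xi_2)\cdot\xi_3\big)\big(H(\xi_1)\cdot H(\xi_3)\big).$$
This function is homogeneous of degree $-6$ and odd under $\xi_1\leftrightarrow\xi_3$. Put $\mu=\varphi^2$. Parseval's identity and this oddness give
$$\Pi_\lambda(U)=(2\pi)^3\lambda^{-6}\sum\mu(|\xi_3|)\,\big(1-\mu(|\xi_1|)\big)\,\mathcal T,$$
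where the sum runs over triads of nonzero points of $\lambda^{-1}\mathbb Z^3$.

This is a Riemann sum in $(\xi_2,\xi_3)$. The summand is a.e. continuous and is bounded by a multiple of
$$\mathbf 1_{|\xi_3|\le C}\,|\xi_3|^{-4/3}\,|\xi_2|^{-7/3}(1+|\xi_2|)^{-7/3}.$$
This function is integrable. After enlarging the constants, it also dominates the associated step functions. So the sums converge to the integral.

**The limit does not depend on the cutoff.** By oddness, replace the weight in the integral by $\frac12(\mu(|\xi_3|)-\mu(|\xi_1|))$. Use polar coordinates and Frullani's identity
$$\int_0^\infty\big(\mu(a\rho)-\mu(b\rho)\big)\frac{d\rho}{\rho}=\log\frac ba.$$
The limit is then a fixed positive multiple of
$$\mathcal P(H)=\int_\Sigma\mathcal T\,\log\frac{|\xi_1|}{|\xi_3|},$$
where $\Sigma$ is the unit sphere of $\{\xi_1+\xi_2+\xi_3=0\}$.

**The limit can be nonzero.** As in [1, 11], we thicken a single triad. Let
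$$\omega_1=(1,0,0),\qquad\omega_2=(-1,2,0),\qquad\omega_3=(0,-2,0),$$
$$v_1=v_3=(0,0,1),\qquad v_2=i(2,1,0).$$
Let $\nu_j\ge0$ be a narrow bump on $S^2$, positive at $\omega_j/|\omega_j|$. With $\pi_\xi$ the projection onto $\xi^\perp$, put
$$H_j(\xi)=|\xi|^{-7/3}\,\pi_\xi\big[\nu_j(\xi/|\xi|)\,v_j+\nu_j(-\xi/|\xi|)\,\bar v_j\big].$$

The coefficient of $z_1z_2z_3$ in the real cubic polynomial $\mathcal P(\sum z_jH_j)$ is
$$\int_\Sigma\ \sum_{(a,b,c)}i\,\big(H_b(\xi_b)\cdot\xi_c\big)\big(H_a(\xi_a)\cdot H_c(\xi_c)\big)\log\frac{|\xi_a|}{|\xi_c|},$$
where the sum runs over the permutations of $(1,2,3)$.

The only linear relation among the $\omega_j$ is $\sum\omega_j=0$. So the integrand is supported near $\pm(\omega_1,\omega_2,\omega_3)/\sqrt{10}$. There it equals a nonnegative weight, not identically zero, times
$$\sum_{(a,b,c)}i\,(v_b\cdot\omega_c)(v_a\cdot v_c)\log\frac{|\omega_a|}{|\omega_c|}+o(1)=-4\log2+o(1)$$
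as the bumps shrink. Hence $\mathcal P(H)\ne0$ for some $H$. Since $\mathcal P$ is cubic, a real multiple of this $H$ gives the limit $\Pi$. ∎
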